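\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Collapsed Limits of Negative K\"ahler-Einstein Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{K\"ahler-Einstein metrics, collapsing, stable surfaces}

\begin{abstract}
A sequence of compact K\"ahler surfaces with $\Ric(g)=-g$ and bounded volume has a thick part, which converges to a stable surface, and a thin part, which collapses. We classify the pointed measured Gromov-Hausdorff limits of the thin part, for arbitrary such sequences. A limit of dimension three is the product of a hyperbolic orbifold with a line, or its quotient by an involution. A limit of dimension two is an Alexandrov surface whose metric solves a real Monge-Amp\`ere equation away from finitely many points. In dimension one there are two possibilities, a cusp and a horn. This is the counterpart for surfaces of general type of the theorem of Sun and Zhang on collapsing K3 surfaces.
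\end{abstract}

\maketitle

\section{Introduction}

\subsection{Negative K\"ahler-Einstein metrics}
By the theorem of Aubin and Yau \cite{Aubin,Yau}, a compact complex manifold with ample canonical bundle carries exactly one K\"ahler metric with $\Ric\omega=-\omega$. The moduli space of such manifolds can therefore be compactified in two ways. Algebraic geometry adds stable varieties \cite{KSB,Alexeev,Kol23}, and Riemannian geometry adds pointed Gromov-Hausdorff limits. One would like to know what these limits are.

The answer is known if the unit ball about the base point has volume bounded below. Stable varieties carry K\"ahler-Einstein metrics \cite{BG}. After work of Tian \cite{Tian} and Ruan \cite{Ruan} on normal crossing degenerations, Song \cite{Song} and Song, Sturm and Wang \cite{SSW} showed that these metrics account for the noncollapsed limits.

The collapsed limits have been described in special families. Y.~Zhang \cite{Zhang} treated toric degenerations, where the limits solve a real Monge-Amp\`ere equation. Mandel \cite{Mandel} built a K\"ahler-Einstein neck over a curve and conjectured that it models the degeneration $f_1f_2=tf_3$ of surfaces in $\C P^3$. Fu, Hein and Jiang \cite{FHJ} described a family of sextics acquiring a simple elliptic singularity. Their gluing uses a horn-shaped member of a family of Calabi ansatz metrics also studied by Biquard and Guenancia \cite{BiG}.

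For general Einstein four-manifolds, Cheeger and Tian \cite{CT} proved that collapse occurs with bounded curvature away from finitely many points. Naber and Tian \cite{NT} and Lott \cite{Lott} studied the limits away from those points. A classification was reached in the Ricci-flat case by Sun and Zhang \cite{SZ}. They showed that a collapsed limit of K3 surfaces of unit diameter is a flat orbifold $T^3/\mathbb{Z}_2$, a singular special K\"ahler sphere, or an interval.

\subsection{Collapsing of negative K\"ahler-Einstein surfaces}
In this paper we give the classification in the negative case. Let $(X_j,\omega_j)$ be compact K\"ahler surfaces with
\[ \Ric\omega_j=-\omega_j,\qquad K_{X_j}^2\le V. \]
The second condition is a bound on the volume. Choose $p_j\in X_j$ and put $v_j=\vol B(p_j,1)$. Along a subsequence, $(X_j,\omega_j,v_j^{-1}\vol,p_j)$ converges in the pointed measured Gromov-Hausdorff topology to a space $(Y,d,\nu,p)$. We may also assume that $X_j$ converges to a stable surface $X_\infty$ in an algebraic family, and that $p_j\to x_\infty\in X_\infty$.

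The normalization $\bar D$ of the conductor of $X_\infty$ has a gluing involution $\iota$. Its components are hyperbolic orbifolds of finite area, as we recall in Section \ref{stablelimit}. We call a zero-dimensional log canonical center of $X_\infty$ an \emph{lc point}. The lc points are the simple elliptic, cusp and degenerate cusp singularities and their quotients.

\begin{theorem}\label{mainthm}
Suppose that $v_j\to0$. Then, after multiplying $\nu$ by a constant, $(Y,d,\nu)$ is one of the following.
\begin{enumerate}
\item \textup{(Dimension three.)} The product $\Sigma\times\R$ with the measure $e^r\,dA\,dr$ or $\cosh r\,dA\,dr$, where $\Sigma$ is a component of $\bar D$ with its hyperbolic metric; or the quotient of the second space by $(y,r)\mapsto(\iota y,-r)$.
\item \textup{(Dimension two.)} An Alexandrov surface homeomorphic to the plane, the half-plane, $S^1\times\R$ or $[0,1]\times\R$. Away from a finite set it has a unimodular affine structure, with mirror charts along the boundary, in which
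\begin{equation}\label{realMA}
g=\tfrac12\phi_{ab}\,dx^adx^b,\qquad \det(\phi_{ab})=e^\phi,\qquad \nu=e^\phi dx^1dx^2
\end{equation}
for a Lipschitz function $\phi$ on $Y$. The tangent cone is a plane or a half-plane at all points but at most one. At that point the cone angle, doubled if the point is on the boundary, is $2\pi\beta$ with $\beta\in\{\frac16,\frac14,\frac13,\frac12,\frac23,\frac34,\frac56\}$.
\item \textup{(Dimension one.)} With $a=\sqrt{3/2}$, the line with the measure $e^{4ar/3}dr$, or the half-line $[0,\infty)$ with the measure $\sinh^{1/3}(ar)\cosh(ar)\,dr$.
\end{enumerate}
Case 1 occurs if and only if $x_\infty$ is not an lc point.
\end{theorem}

There is no assumption on the singularities of $X_\infty$, and the $X_j$ need not lie in a one-parameter family. The spaces in case 3 are the quotients of the complex hyperbolic cusp and of the horn of \cite{FHJ} by the Heisenberg group. For the family $f_1f_2=tf_3$, with $f_1=0$ and $f_2=0$ meeting transversally in a curve $D$, there are no lc points. The collapsed limits are then exactly the two weighted cylinders $D\times\R$ that appear in Mandel's neck.

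As in \cite{SZ}, the result in dimension two is a structure theorem: we do not decide which of these affine surfaces occur. Nor do we study the bubbles that form at smaller scales.

The main estimate is a substitute, in the thin part, for the partial $C^0$ estimate of \cite{DS}.

\begin{theorem}\label{submainthm}
For every $V$ there are constants $m$ and $C$ with the following property. If $(X,\omega)$ is a compact K\"ahler surface with $\Ric\omega=-\omega$ and $K_X^2\le V$, and $p\in X$, then some $s\in H^0(X,mK_X)$ has no zeros on $B(p,1/C)$ and satisfies $|\nabla\log|s||\le C$ there.
\end{theorem}

To prove these theorems we compare $\omega_j$ with a Fubini-Study metric. Algebraic geometry bounds the relative potential from above and limits the growth of the algebraic volume form (Section \ref{families}). In the other direction, a short geodesic loop forces the surface to be exponentially close to the singular locus of the family (Section \ref{collapse}). Together these facts bound the potential from below. They also show that at least two directions collapse near an lc point, and this yields the gradient estimate (Section \ref{estimates}). Finally we identify the limits, using the Lipschitz limit of the potentials to control the points where curvature concentrates (Section \ref{limits}).

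The use of the $\epsilon$-regularity theorem and of local nilpotent symmetry follows \cite{NT,Lott,SZ}. The toroidal computation of volumes is in the spirit of \cite{BJ}. Double logarithmic bounds for K\"ahler-Einstein potentials near log canonical singularities appear in \cite{BG,DGG,DFS,Tang}. We need bounds that are uniform over a base of any dimension and have the exact leading coefficient along the double curve, and we derive them by a different method.

\section{Stable Families}\label{families}

We write $dd^c=i\partial\bar\partial$ and $\Delta=\tr_\omega dd^c$, which is half the Riemannian Laplacian. The letters $C$ and $c$ denote positive constants independent of $j$. We pass to subsequences freely, take $j$ large, and often omit it from the notation. Until Section \ref{limits} we do not assume that $v_j\to0$.

\subsection{The stable limit}\label{stablelimit}
Stable surfaces with $K^2\le V$ form a proper Deligne-Mumford stack of finite type \cite{KSB,Alexeev,Kol23}. Hence the $X_j$ are fibers $X_{b_j}$ of one stable family $\pi:\cX\to B$ over a projective base, and $mK_{\cX/B}$ is a relatively very ample line bundle for some $m=m(V)$. We may assume that $B$ is irreducible, that $b_j\to b_\infty$, and that each proper Zariski closed subset contains only finitely many $b_j$. These properties survive if we replace $B$ by a modification or by an \'etale neighborhood of $b_\infty$, and the fiber $X_\infty$ does not change.

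Let $D$ be the one-dimensional part of the singular locus of $X_\infty$. Along $D$ the surface has normal crossings at all but finitely many points. The map $\bar D\to D$ has degree two and involution $\iota$. By adjunction, $K_{X_\infty}$ pulls back to the ample divisor
\[ K_{\bar D}+\sum(1-1/k_i)\,y_i,\qquad k_i\in\{2,3,\dots,\infty\}. \]
The sum is $\iota$-invariant, and $k_i=\infty$ exactly at the points over lc points \cite[Chapters 3--5]{Kol13}. So each component of $\bar D$ has a metric of curvature $-1$ with cone angle $2\pi/k_i$ at $y_i$. The points with $k_i=\infty$ are cusps and are removed.

Let $\cZ\subset\cX$ be the locus where $\pi$ is not smooth, with the ideal $\mathrm{Fitt}_2\,\Omega_{\cX/B}$. Shrinking $B$, we embed $\cX$ in $\C P^N\times B$ by sections $s_0,\dots,s_N$ of $mK_{\cX/B}$.

\begin{lemma}\label{setup}
After a change of base, $B$ is smooth and affine and there is a closed set $\cS\subset\cZ$, finite over $B$, with the following properties.
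\begin{enumerate}
\item Near each point of $\cZ\setminus\cS$ the family is $\{u_1u_2=t(b)\}\times\C_y$ for a function $t$ on the base.
\item There is a homogeneous form $h$ vanishing on $\cZ$ such that, for each component $\cD$ of $\cZ$ not contained in $\cS$,
\[ \{h=0\}\cap\pi^{-1}(\pi(\cD))=\cD\cup\cD' \]
with $\cD'$ closed and $\cD\cap\cD'\subset\cS$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pick a normal crossing point on each component of $D$. By the Morse lemma the family is \'etale locally $u_1u_2=F(y,b)$. The Taylor coefficients of $F$ in $y$ generate a nonzero ideal on an \'etale neighborhood of $b_\infty$. Blow up these ideals and resolve, so that $\pi(\cZ)$ lies in a simple normal crossing divisor. Then $F=t(b)F_1(y,b)$ with $F_1(\cdot,b_\infty)\not\equiv0$. Thus the normal form in (1) holds \'etale locally at some point of each component of $D$. The points of $\cZ$ where it fails form a closed set $\cS_0$ whose intersection with $X_\infty$ is finite.

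If $\cD\not\subset\cS_0$ then $\pi(\cD)$ is a smooth divisor. Near a general point of $D$ lying on $\cD$, the function $t$ vanishes on $\pi(\cD)$. A general form of large degree in the ideal of $\cZ$ is there equal to $\alpha_1u_1+\alpha_2u_2$ with $\alpha_1\alpha_2\ne0$. So near this point $\{h=0\}\cap\pi^{-1}(\pi(\cD))=\cD$. Let $\cD'$ be the union of the remaining components. Then $\cD\cap\cD'\cap X_\infty$ is finite. Add the sets $\cD\cap\cD'$ to $\cS_0$ and shrink $B$.
\end{proof}

We call a chart as in (1) a \emph{nodal chart}. In it the ideal of $\cZ$ is $(u_1,u_2)$.

\subsection{Distance to the singular set}
On the fibers put
\[ \mu=\Big(\sum|s_i|^2\Big)^{1/m},\qquad \theta=dd^c\log\mu=\tfrac1m\omega_{FS}, \]
where $\mu$ is viewed as a volume form. Define $\varphi$ by $\omega^2=e^\varphi\mu$. The Einstein equation says that $\omega=\theta+dd^c\varphi$.

Choose forms $J_a$ and $\sigma_a$ of some degree $k$ that generate the ideal sheaves of $\cZ$ and $\cS$. Using Fubini-Study norms, set
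\[ \ell=-\log\sum|J_a|^2,\qquad \ell'=-\log\sum|\sigma_a|^2 . \]
We scale the forms so that $\ell,\ell'\ge100km$ near $X_\infty$. By the \L ojasiewicz inequality, $\ell$ and $\ell'$ are comparable to the logarithms of the inverse distances to $\cZ$ and $\cS$. In particular $\ell'\le C\ell$. Also
\begin{equation}\label{ddcl}
dd^c\ell,\ dd^c\ell'\le km\,\theta,\qquad dd^c\log\ell,\ dd^c\log\ell'\le\theta/100 .
\end{equation}

Near a point of $X_\infty$ where, say, $s_0\ne0$, we use the affine coordinates $Z=(s_i/s_0)$ and the functions
\[ \phi=\varphi+\tfrac1m\log(1+|Z|^2),\qquad \rho=\log\sum|J_a(1,Z)|^2,\qquad \rho'=\log\sum|\sigma_a(1,Z)|^2 . \]
All three are plurisubharmonic. We have $dd^c\phi=\omega$, $\rho=-\ell+O(1)$ and $\rho'=-\ell'+O(1)$. Up to a constant, $\phi=-\frac1m\log|s_0|^2_\omega$.

In a nodal chart $\{|u_1|,|u_2|,|y|<1\}$ put $\tau=-\log|u_1|$ and $T=-\log|t(b_j)|$. There $X_j$ is the product of an annulus and a disc. Let $\omega_{\rm mod}$ be the product of their hyperbolic metrics. On compact subsets of the chart,
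\begin{equation}\label{nodal}
\begin{gathered}
\ell=2\min(\tau,T-\tau)+O(1),\qquad \mu\asymp\Big|\frac{du_1}{u_1}\wedge dy\Big|^2,\\
\omega_{\rm mod}\asymp\frac{1}{\ell^2}\Big|\frac{du_1}{u_1}\Big|^2+|dy|^2 .
\end{gathered}
\end{equation}

\begin{lemma}\label{loj}
The form $\eta=(1+km)\theta-dd^c\ell+i\partial\ell\wedge\bar\partial\ell$ satisfies
\[ \theta\le\eta\le\ell^2(\theta-2dd^c\log\ell),\qquad \mu\le Ce^{C\ell'}\theta\wedge\eta\le Ce^{C\ell}\theta^2 . \]
\end{lemma}

\begin{proof}
The first two inequalities follow from Equation \ref{ddcl}. Since $\eta=(1+km)\theta+e^\ell dd^ce^{-\ell}$ and $e^{-\ell}$ is smooth on the ambient space, $\eta\le Ce^\ell\theta$. This gives the last inequality.

In a nodal chart we have $u_1du_2=-u_2du_1$ along the fibers, so
\[ \eta\ge c\,\frac{|du_1|^2+|du_2|^2}{|u_1|^2+|u_2|^2}=c\Big|\frac{du_1}{u_1}\Big|^2 . \]
Thus the semialgebraic function $\mu/(\theta\wedge\eta)$ is locally bounded near every point of $\cX\setminus\cS$. It is therefore bounded by a power of $e^{\ell'}$.
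\end{proof}

\subsection{Growth of the algebraic volume form}
This is the one estimate that uses log canonicity.

\begin{proposition}\label{mass}
For $\lambda,\lambda'\ge1$ we have $\mu(X_j\cap\{\ell\le\lambda,\ \ell'\le\lambda'\})\le C\lambda\lambda'$. If $x_0\in\cS\cap X_\infty$ is not an lc point, it has a neighborhood $U$ such that
\[ \int_{X_j\cap U\cap\{\ell\le\lambda\}}e^{c\ell'}\mu\le C\lambda . \]
\end{proposition}

\begin{proof}
Blow up the ideals of $\cZ$ and $\cS$ and apply weak toroidalization \cite[Theorem 1.1]{ADK}. We obtain smooth modifications $\cX'\to\cX$ and $B'\to B$, with normal crossing boundaries $\sum E_i$ and $\partial B'$, such that $\cX'\to B'$ is locally monomial. The boundary $\sum E_i$ contains the preimage of $\pi(\cZ)$, and its complement embeds in $\cX$. The preimages of $\cZ$ and $\cS$ are unions of components $E_i$. The pair $(\cX\times_BB',\pi^{-1}\partial B')$ is log canonical by inversion of adjunction \cite[Chapter 4]{Kol23}, so the log discrepancies $a_i$ of the $E_i$ are nonnegative.

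By properness it suffices to work in one chart of $\cX'$. There the map is $\zeta\mapsto\zeta^M$ for an integer matrix $M$ whose real kernel $W$ is a plane. Each coordinate $\zeta_i$ either defines a divisor $E_i$ through the center of the chart or is a unit. On a fiber, $\mu$ is comparable to $\prod|\zeta_i|^{2a_i}$ times Haar measure. In the variables $x_i=-\log|\zeta_i|$, Haar measure becomes Lebesgue measure on a translate of $W$.

Let $I_1$ be the set of boundary indices for which $a_i=0$ and $E_i$ does not map into $\cS$. Let $I_0\subset I_1$ consist of those for which $E_i$ does not map into $\cZ$. We claim that
\begin{equation}\label{ranks}
W\not\subset\R^{I_1},\qquad W\cap\R^{I_0}=0 .
\end{equation}
Suppose that $W\subset\R^{I_1}$. Start from a general point of $\bigcap_{I_1}E_i$, which lies over $\cX\setminus\cS$, and move to $x_i=R$ for $i\in I_1$. As $R\to\infty$, the fiber through the new point has mass at least $cR^2$ in any fixed neighborhood of the starting point. But by Equation \ref{nodal} this mass is at most $C(1+|\log|t||)$, which is at most $CR$ because $t$ is a monomial times a unit. This proves the first claim. If the second fails, the same argument gives mass at least $cR$ near a smooth point of $\pi$, which is absurd.

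By Equation \ref{ranks} there are $i\notin I_1$ and $i'\notin I_0$ such that $x_i$ and $x_{i'}$ are coordinates on $W$. Either $x_i$ is bounded, or $a_i>0$, or $x_i\le C\ell'$. So integration in $x_i$ contributes at most $C\lambda'$. In the same way, integration in $x_{i'}$ contributes at most $C\lambda$.

For the second statement, let $\sigma$ be a general linear combination of the $\sigma_a$. Since $x_0$ is not an lc point, $(X_\infty,\epsilon\{\sigma=0\})$ is semi-log canonical near $x_0$ for small $\epsilon>0$. By inversion of adjunction, $a_i>0$ for every $E_i$ that maps into $\cS$ and has a point over $x_0$. In charts centered over $x_0$ we thus have $\ell'\le C(1+\sum a_ix_i)$. Repeat the computation for $e^{c\ell'}\mu$, with $a_i/2$ in place of $a_i$. The integral in $x_i$ is now bounded.
\end{proof}

\subsection{An upper bound for the potential}

\begin{proposition}\label{upper}
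On $X_j$ we have $\varphi\le C$ and $\varphi\le-2\log\ell+C\log\ell'$.
\end{proposition}

\begin{proof}
In a nodal chart, the Schwarz lemma for volume forms gives $\omega^2\le\omega_{\rm mod}^2$. The same argument applies to a bidisc about a smooth point of $\pi$. Hence $\varphi\le-2\log\ell+C$ on compact subsets of $\cX\setminus\cS$.

Let $U$ be a small ball about a point of $\cS\cap X_\infty$, whose boundary avoids $\cS$ for $b$ near $b_\infty$. The maximum principle for $\phi$ gives $\varphi\le C$ on $U$. Take $q\in X_j\cap U$ and put $\lambda=\ell(q)$, $\lambda'=\ell'(q)$. If $\lambda\le K\lambda'$, where $K$ is a large constant, there is nothing more to prove. Otherwise $q$ lies within $e^{-c\lambda}$ of a component $\cD$ as in Lemma \ref{setup}.

View $h$ as a function in the affine chart, and consider the curve $\Gamma=X_j\cap\bar U\cap\{h=h(q)\}$. Both $|h(q)|$ and the distance from $b_j$ to $\pi(\cD)$ are at most $e^{-c\lambda}$. By the \L ojasiewicz inequality, $\Gamma$ lies within $e^{-c_1\lambda}$ of $\cD\cup\cD'$, and a point this close to both sets has $\ell'\ge c_2\lambda$. Therefore the component of $\Gamma\cap\{\ell'<c_2\lambda\}$ containing $q$ stays within $e^{-c_1\lambda}$ of $\cD$. On it $\ell\ge c\lambda$.

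The function $\phi+A\lambda^{-1}(\log\lambda)\rho'$ is subharmonic on this component. It is at most $-2\log\lambda+C$ at boundary points in $\partial U$. If $Ac_2\ge2$, the same bound holds at boundary points where $\ell'=c_2\lambda$. So
\[ \varphi(q)\le-2\log\lambda+C+A\lambda'\,\frac{\log\lambda}{\lambda}\le-2\log\lambda+C+A\log\lambda' . \qedhere \]
\end{proof}

\section{Collapsing with Bounded Curvature}\label{collapse}

\subsection{Convergence of Riemannian manifolds}\label{background}
We collect the facts that we need about the limit $Y$. They hold for any choice of base points.

\subsubsection{Consequences of the Ricci bound}
We use the gradient estimate, the mean value inequality and the heat kernel bounds under a lower Ricci bound \cite{PLi}. Their constants do not depend on $v_j$. The lower bound for the heat kernel shows that if $w\ge0$ and $\Delta w\le C$ on $X_j$, then
\begin{equation}\label{harnack}
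\fint_{B(q,R)}w\le C_R\,(w(q)+1).
\end{equation}
Applying the gradient estimate to a harmonic function on the product with a line, we see that if $\Delta\phi=2$ on $B(q,r)$, then
\begin{equation}\label{gradest}
|\nabla\phi|(q)\le C_r\big(1+\operatorname{osc}_{B(q,r)}\phi\big).
\end{equation}

\subsubsection{Regular points}
The integral $\int_{X_j}|\mathrm{Rm}|^2$ is a fixed multiple of the Euler characteristic, so it is bounded. Cheeger and Tian \cite{CT} proved that for $r\le1$, if the integral over $B(q,r)$ is below a universal constant, then $|\mathrm{Rm}|\le Cr^{-2}$ on $B(q,r/2)$. So there is a finite set $P\subset Y$ such that, near points converging to $q\notin P$, the curvature of $X_j$ is eventually at most $C(1+d(q,P)^{-2})$. We call the points of $Y\setminus P$ \emph{regular}.

At a regular point $q$, Fukaya's theory \cite{Fuk87,Fuk88} provides a \emph{chart}; see also \cite{Lott,SZ}. This is a sequence of local biholomorphisms $\Phi_j$ from a ball $\B\subset\C^2$ to $X_j$ with the following properties.
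\begin{itemize}
\item The metrics $\Phi_j^*\omega_j$ converge smoothly to a K\"ahler-Einstein metric, which we again call $\omega$.
\item The finite pseudogroups $\Gamma_j$ of local deck transformations converge to a local Lie group $G$ of holomorphic isometries. Its Lie algebra $\fn$ is nilpotent.
\item A neighborhood of $q$ is isometric to $\B/G$. On it, $\nu$ is the quotient of the Riemannian volume by a Haar measure.
\item The order of $\Gamma_j$ and the multiplicity of $\Phi_j$ are comparable to $1/v_j$.
\end{itemize}
We shrink $\B$ when convenient, and we let constants depend on the chart. By the last property, the mean of a nonnegative function over $\B$ is bounded by a multiple of its mean over a ball of fixed radius in $X_j$.

\subsubsection{The singular points}
If $Y$ contains an open subset isometric to an interval, then $Y$ is a one-dimensional manifold, and $\nu$ has a continuous density that is positive in the interior \cite{KL}. Otherwise, from any regular point almost every point can be reached by a minimal geodesic avoiding $P$. Indeed, geodesics in $Y$ do not branch \cite{Deng}, so those that continue past a given point of $P$ sweep out a single geodesic. In this case $Y\setminus P$ is connected, and $Y$ is the completion of its length metric.

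\subsection{Short loops}
Fix a chart. For $\gamma\in\Gamma_j$ let $\|\gamma\|=\sup|\gamma-\id|$. Since $\gamma$ is an isometry, this norm is comparable both to the size of the $1$-jet of $\gamma-\id$ at the origin and to its $C^2$ norm.

\begin{lemma}\label{loops}
There are numbers $0<\epsilon_1\le\epsilon_2\le1$, depending on $j$, with the following properties.
\begin{enumerate}
\item For $a=1,2$, either $\epsilon_a=1$, or $\epsilon_a=\|\gamma_a\|\to0$ for some $\gamma_a\in\Gamma_j$ and $(\gamma_a-\id)/\epsilon_a$ converges to a nonzero $\xi_a\in\fn$.
\item $v_j\ge c\,\epsilon_1\epsilon_2^7$.
\item If $\epsilon_2\to0$, then $\xi_1$ and $\xi_2$ commute and are linearly independent over $\C$ on a dense open set.
\item Every ball in $\B$ on which $\theta\le C\omega$ contains a fixed smaller ball on which
\[ \theta^2\le Ce^{-c/\epsilon_1}\omega^2,\qquad \theta\le Ce^{-c/\epsilon_2}\omega . \]
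\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma_1$ be a nontrivial element of least norm. Let $\gamma_2$ have least norm among the elements that are not powers $\gamma_1^n$ with $|n|\,\|\gamma_1\|$ below a small fixed constant. Put $\epsilon_a=\|\gamma_a\|$ if this tends to zero, and $\epsilon_a=1$ otherwise. This gives (1).

At most $C\epsilon_2/\epsilon_1$ elements have norm less than $c\epsilon_2$. The $1$-jets of elements of $\Gamma_j$ lie in the unitary frame bundle, which has dimension $8$. Covering it by $C\epsilon_2^{-8}$ sets of diameter $c\epsilon_2$ gives $\#\Gamma_j\le C\epsilon_1^{-1}\epsilon_2^{-7}$. This is (2).

Suppose $\epsilon_2\to0$. The commutator of $\gamma_1$ and $\gamma_2$ has norm at most $C\epsilon_1\epsilon_2<\epsilon_1$, so it is trivial. Hence $[\xi_1,\xi_2]=0$. If $\xi_2=\pm\xi_1$, let $n$ be the integer nearest to $\epsilon_2/\epsilon_1$. Then $\|\gamma_1^{\mp n}\gamma_2\|\le\epsilon_1/2+o(\epsilon_2)<\epsilon_2$, contrary to the choice of $\gamma_2$. So $\xi_1$ and $\xi_2$ are not constant multiples of each other.

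Because $\Ric\omega=-\omega$, a multiple of $\operatorname{div}(J\xi_1)$ is a Hamiltonian for $\xi_1$. It is invariant under every holomorphic Killing field that commutes with $\xi_1$. Thus
\begin{equation}\label{isotropic}
[\xi_1,\xi_2]=0\quad\Longrightarrow\quad\omega(\xi_1,\xi_2)=0 .
\end{equation}
If $\xi_2$ were a meromorphic multiple of $\xi_1$, the factor would therefore be real, hence constant. This proves (3).

For (4), shrink the ball so that the coordinates $Z_i$ are bounded on it and those $\xi_a$ that are defined are pointwise independent over $\C$. Let $\gamma=\gamma_a$ with $\epsilon=\epsilon_a\to0$. By Neishtadt's theorem, in the form given in \cite{GV}, there is a holomorphic vector field $\zeta=\gamma-\id+O(\epsilon^2)$ on a smaller ball whose time-one map differs from $\gamma$ by at most $Ce^{-c/\epsilon}$. For $w$ in a still smaller ball, the function $F(z)=Z_i(\exp(z\zeta)w)$ is bounded and holomorphic for $|z|\le c/\epsilon$. Since $Z_i\circ\gamma=Z_i$, the difference $\delta F(z)=F(z+1)-F(z)$ is $O(e^{-c/\epsilon})$. Newton's interpolation formula gives
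\[ F'(0)=\sum_{i=1}^n\frac{(-1)^{i-1}}{i}\,\delta^iF(0)+O\big((Cn\epsilon)^n\big). \]
Taking $n$ to be a small multiple of $1/\epsilon$, we find $|dZ(\zeta)|\le Ce^{-c/\epsilon}$. So $dZ$ is exponentially small in one complex direction if $\epsilon_1\to0$, and in two uniformly independent directions if $\epsilon_2\to0$.
\end{proof}

\begin{lemma}\label{local}
Every ball in $\B$ on which $\theta\le C\omega$ contains a fixed ball $\B'$ with the following properties. Put $\lambda=\inf_{\B'}\ell$ and $\lambda'=\inf_{\B'}\ell'$. Then
\begin{equation}\label{vlower}
v_j\ge c\,\epsilon_2^7/\lambda ,
\end{equation}
and on a set $E\subset\B'$ with at least three quarters of the volume,
\begin{equation}\label{onE}
\ell\le C\lambda,\qquad \ell'\le C\lambda',\qquad e^{-\varphi}\le C\lambda^2e^{C\lambda'-c/\epsilon_2}.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\B'$ so that Lemma \ref{loops}(4) holds on $8\B'$. By Lemma \ref{loj} and Proposition \ref{upper},
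\[ 1=\frac{\mu}{\theta^2}\cdot\frac{\theta^2}{\omega^2}\cdot e^\varphi\le Ce^{C\ell-c/\epsilon_1}. \]
So $\epsilon_1\ge c/\lambda$, and Equation \ref{vlower} follows.

On $8\B'$ we have $\Delta\ell,\Delta\ell'\le C$. By the weak Harnack inequality, $\ell/\lambda$ and $\ell'/\lambda'$ are bounded below and bounded in $L^1$ on $2\B'$. Hence $\log(\ell/\lambda)$ is bounded in $L^1$. Integrating the inequality $\ell^{-2}\tr_\omega\eta\le C-2\Delta\log\ell$ against a cutoff function, we see that $\ell^{-2}\tr_\omega\eta$ is bounded in $L^1(\B')$. Let $E$ be the set where this function, $\ell/\lambda$ and $\ell'/\lambda'$ are all below a large constant. On $E$, Lemma \ref{loj} gives
\[ e^{-\varphi}\le Ce^{C\ell'}\,\frac{\theta\wedge\eta}{\omega^2}\le Ce^{C\lambda'}e^{-c/\epsilon_2}\lambda^2 . \qedhere \]
\end{proof}

\section{Estimates for the Potential}\label{estimates}

\subsection{The lower bound and the Schwarz lemma}

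\begin{proposition}\label{lower}
On $X_j$ we have $|\varphi+2\log\ell|\le C\log\ell'$.
\end{proposition}

\begin{proof}
The upper bound is Proposition \ref{upper}. Put $H=\varphi+2\log\ell+8\log\ell'$. By Equation \ref{ddcl},
\begin{equation}\label{lapH}
\Delta H\le2-\tfrac12\tr_\omega\theta .
\end{equation}
Suppose that $\min H\to-\infty$. Take the limit based at minimum points of $H$, and fix a chart at a regular point. By Equation \ref{harnack}, $H-\min H$ is bounded in $L^1(\B)$. By Equation \ref{lapH}, $\theta$ has bounded mass on smaller balls, and so it has local potentials that are bounded in $L^1$. Thus homogeneous coordinates for the maps $\B\to\C P^N$ can be chosen to converge to a limit that is not identically zero. On a ball where the limit does not vanish we have $\theta\le C\omega$.

Apply Lemma \ref{local} there. Shrinking $E$ to half the volume of $\B'$, we may assume that $H\le\min H+C$ on $E$. There are two cases.

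If $1/\epsilon_2$ exceeds a large multiple of $\lambda'$, Equation \ref{onE} gives $\varphi\ge-2\log\lambda-C$ on $E$.

Otherwise $\epsilon_2\ge c/\lambda'$, and Equation \ref{vlower} gives $v_j\ge c\lambda^{-1}\lambda'^{-7}$. By Proposition \ref{mass},
\[ \int_Ee^{-\varphi}\omega^2\le Cv_j^{-1}\mu(\Phi_j(E))\le C\lambda^2\lambda'^8 . \]

In both cases $H\ge-C$ at some point of $E$, which is a contradiction.
\end{proof}

\begin{proposition}\label{schwarz}
On $X_j$ we have $\theta\le C\omega$.
\end{proposition}

\begin{proof}
The Chern-Lu inequality gives $\Delta\log\tr_\omega\theta\ge-1-C\tr_\omega\theta$. By Equation \ref{lapH} and the maximum principle for $\log\tr_\omega\theta-AH$, with $A$ large,
\[ \tr_\omega\theta\le Ce^{A(H-\min H)}\le C\ell'^{\,C}. \]
This proves the claim away from $\cS$, and in particular on the boundary of a small ball $U$ about each point of $\cS\cap X_\infty$. On $U$ the form $\theta$ is comparable to the flat form $\theta_0=dd^c|Z|^2$, for which
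\[ \Delta(\log\tr_\omega\theta_0+|Z|^2)\ge\tr_\omega\theta_0-1 . \]
The maximum principle on $U$ finishes the proof.
\end{proof}

\subsection{Volume near the special points}
Now $\Delta\ell$, $\Delta\ell'$ and $|\Delta\varphi|$ are bounded above on all of $X_j$. For the given base points put
\[ \lambda=\inf_{B(p_j,1)}\ell,\qquad \lambda'=\inf_{B(p_j,1)}\ell' . \]
By Equation \ref{harnack}, on each ball $B(p_j,R)$ the functions $\ell/\lambda$ and $\ell'/\lambda'$ are bounded below and have bounded mean. In particular, $\lambda$ and $\lambda'$ are comparable to the numbers so named in Lemma \ref{local}, for any chart.

By Proposition \ref{lower}, the mean of $|\varphi+2\log\lambda|$ over $B(p_j,R)$ is at most $C_R\log\lambda'$. The mean value inequality turns this into a pointwise bound. By Proposition \ref{schwarz}, the potential $\phi$ is defined on a ball of definite size about each point. So Equation \ref{gradest} gives
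\begin{equation}\label{roughgrad}
|\nabla\varphi|\le C_R\log\lambda'\quad\text{on }B(p_j,R).
\end{equation}

If $\lambda'\to\infty$, then each ball $B(p_j,R)$ converges in $\cX$ to a single point $x_\infty\in\cS$. In that case a second direction must collapse, at a definite rate.

\begin{proposition}\label{second}
If $\lambda'\to\infty$, then $v_j\le C(\log\lambda')^2/(\lambda\lambda')$. Consequently, in every chart,
\[ \epsilon_2^7\le C(\log\lambda')^2/\lambda' . \]
\end{proposition}

\begin{proof}
Let $\sigma$ be a general linear combination of the $\sigma_a$. Choose a ball $U$ about $x_\infty$ such that $\bar U$ meets $\{\sigma=0\}\cap\cZ\cap X_\infty$ only at $x_\infty$. For a large constant $K$, at least half of $B(p_j,1)$ lies in
\[ Q=X_j\cap U\cap\{\lambda\le\ell\le K\lambda,\ \lambda'\le\ell'\le K\lambda'\}. \]
Put $\rho''=\log|\sigma(1,Z)|^2\le\rho'+C$, and consider the plurisubharmonic functions
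\[ \chi=\max\Big(\frac{\rho}{\lambda},\frac{\rho''}{\lambda'}\Big),\qquad w=\phi+2\log\lambda+\frac{\rho'}{\lambda'} . \]
The set $O=X_j\cap U\cap\{\chi<-1/2\}$ is relatively compact in $U$, and $\chi\le-1+o(1)$ on $Q$.

On $\bar O$ we have $\ell\ge\lambda/3$, so Proposition \ref{lower} gives $w\le C\log\ell'-\ell'/\lambda'$. The same proposition bounds $w$ from below on $Q$. Thus, with $L$ a large multiple of $\log\lambda'$, we have $w\le L$ on $\bar O$ and $w\ge-L$ on $Q$. The function $L+6L(\chi+1/2)$ is then at least $w$ on $\partial O$ and less than $w$ on $Q$. By the comparison principle \cite{BT},
\[ \int_Q\omega^2\le\int_Q(dd^cw)^2\le36L^2\int_O(dd^c\chi)^2 . \]

The function $\rho''$ is pluriharmonic where it is finite, so $\chi=\rho/\lambda$ on the support of $dd^c\chi$. Hence
\[ (dd^c\chi)^2=dd^c(\chi\,dd^c\chi)=\lambda^{-1}dd^c\rho\wedge dd^c\chi . \]
On the affine part of $X_j$, which has bounded degree, $\rho$ and $\chi$ grow at most like $C\log|Z|$ and $C(\lambda^{-1}+\lambda'^{-1})\log|Z|$. Since $\lambda'\le C\lambda$, the total mass of $(dd^c\chi)^2$ is at most $C/(\lambda\lambda')$. This bounds $v_j$. The bound for $\epsilon_2$ follows from Equation \ref{vlower}.
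\end{proof}

\subsection{The gradient estimate}

\begin{proposition}\label{gradient}
On $X_j$ we have $|\nabla\varphi|\le C$.
\end{proposition}

\begin{proof}
Suppose that $M_j=\max|\nabla\varphi|\to\infty$, and let the base points $p_j$ be maximum points. By Equation \ref{roughgrad}, $M_j\le C\log\lambda'$. So $\lambda'\to\infty$, and a single potential $\phi_j=-\frac1m\log|s_0|^2+\text{const}$ is defined on balls about $p_j$ of arbitrarily large radius. The functions $(\phi_j-\phi_j(p_j))/M_j$ converge to a Lipschitz function $\phi_\infty$ on $Y$. By Equation \ref{gradest} it is not constant.

In a chart at a regular point write $\Phi_j^*s_0=e^{-mF_j}(dw_1\wedge dw_2)^m$. Then $\phi_j=2\operatorname{Re}F_j+\log\det(\Phi_j^*\omega_j)+\text{const}$, so $|dF_j|\le CM_j$. The section $\Phi_j^*s_0$ is invariant under $\gamma_1$ and $\gamma_2$. Therefore
\[ F_j\circ\gamma_a-F_j\equiv\log\det d\gamma_a\pmod{2\pi i/m}. \]
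The right side is $O(\epsilon_a)$. The left side is $O(M_j\epsilon_2)$, which tends to zero by Proposition \ref{second}. So the congruence is an equality.

Divide it by $M_j\epsilon_a$. The limit of $(F_j-F_j(0))/M_j$ is a holomorphic function annihilated by $\xi_1$ and $\xi_2$. By Lemma \ref{loops}(3) it is constant. Thus $\phi_\infty$ is locally constant on $Y\setminus P$. Since it is continuous and $P$ is finite, it is constant, which is a contradiction.
\end{proof}

\section{Limiting Geometry}\label{limits}

From now on $v_j\to0$. The total volume of $X_j$ is bounded below, so $Y$ is noncompact. By Proposition \ref{schwarz}, the inclusions $X_j\subset\cX$ converge to a Lipschitz map $f:Y\to X_\infty$ with $f(p)=x_\infty$.

Near a smooth point of $X_\infty$, Propositions \ref{lower} and \ref{schwarz} make $\omega$ comparable to $\theta$, so there is no collapse. Hence $f(Y)\subset D\cup\cS$. Since $Y$ is connected, either $f(Y)$ meets $D^\circ=D\setminus\cS$, or $f(Y)$ is a single point of $\cS$.

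\subsection{Limits over the double curve}

\begin{proposition}\label{dim3}
If $f(Y)$ meets $D^\circ$, then $Y$ is as in case 1 of Theorem \ref{mainthm}, and $f(Y)$ contains no lc point.
\end{proposition}

\begin{proof}
\textbf{Step 1. Convergence in nodal charts.} On compact subsets of a nodal chart, $\omega^2\asymp\omega_{\rm mod}^2$ by Proposition \ref{lower}. By Proposition \ref{schwarz}, the chart contains a ball of definite radius about each of these points. On that ball $\tau$ and $T-\tau$ are positive and harmonic, so
\[ |\nabla\tau|\le C\min(\tau,T-\tau). \]
Also $|\nabla y|\le C$. Thus $\omega_{\rm mod}\le C\omega$, and the two metrics are comparable.

Take $q_j\to q$ with $f(q)\in D^\circ$. Order $u_1,u_2$ so that $\tau_j=\tau(q_j)\le T/2$. Then $\tau_j\to\infty$. Put
\[ L=\lim T/\tau_j\in[2,\infty],\qquad I=(0,L),\qquad w=-\tau_j^{-1}\log u_1,\qquad x=\operatorname{Re}w . \]
The choice of $u_1$ selects a point of $\bar D$ over $f(q)$. Let $\Sigma$ be its component, and let $\Sigma^\circ\subset\Sigma$ be the part over $D^\circ$. Cover $\Sigma^\circ$ by nodal charts. On overlaps $u_1$ changes by a unit, so $w$ changes by $o(1)$.

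By the Evans-Krylov estimates in the coordinates $(y,w)$, the functions $\varphi+2\log\tau_j$ converge smoothly to a function $\psi$ on $\Sigma^\circ\times(I+i\R)$. It does not depend on $\operatorname{Im}w$, because the period $2\pi/\tau_j$ tends to zero. It solves
\begin{equation}\label{limiteq}
(\theta+dd^c\psi)^2=e^\psi\,\mu_\Sigma\wedge i\,dw\wedge d\bar w .
\end{equation}
Here $\mu_\Sigma$ is a constant multiple of $(\sum|\operatorname{Res}s_i|^2)^{1/m}$. The quotient of this metric by $i\R$ comes with a local isometry $\Sigma^\circ\times I\to Y$.

\textbf{Step 2. The limit is a product.} Let $e^{\psi_I}i\,dw\wedge d\bar w=dd^c\psi_I$ be the hyperbolic metric of $I+i\R$. Then $e^{\psi_I}\asymp\min(x,L-x)^{-2}$. By Proposition \ref{lower} and Equation \ref{nodal},
\[ |\psi-\psi_I|\le C\log\ell' \]
on all of $\Sigma^\circ\times I$.

Write the hyperbolic metric of $\Sigma$ as $\frac12e^{\psi_\Sigma}\mu_\Sigma=\theta+dd^c\psi_\Sigma$. The function $\psi_\Sigma$ is bounded at cone points and has double logarithmic growth at cusps. So $\psi_0=\psi_\Sigma+\psi_I$ is a second solution of Equation \ref{limiteq} satisfying the same bound. We claim that $\psi=\psi_0$.

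Let $r$ be hyperbolic arc length on $I$. For small $\kappa>0$, the function
\[ \psi_1=\psi_I-\kappa\ell'-\kappa\sqrt{1+r^2} \]
satisfies $\theta+dd^c\psi_1\ge0$, and both $\psi-\psi_1$ and $\psi_0-\psi_1$ are bounded below. For $0<\delta<1$ the function $\psi-(1-\delta)\psi_0-\delta\psi_1$ tends to $+\infty$ at infinity in $\Sigma^\circ\times I$. At its minimum,
\[ \theta+dd^c\psi\ge(1-\delta)(\theta+dd^c\psi_0), \]
and Equation \ref{limiteq} gives $\psi-\psi_0\ge2\log(1-\delta)$. So the minimum is at least $2\log(1-\delta)-C\delta$. Letting $\delta\to0$ gives $\psi\ge\psi_0$. The reverse inequality is proved in the same way.

Thus we have a local isometry $\Pi:\Sigma^\circ\times\R\to Y$ from the Riemannian product. The density of $\nu$ is proportional to $e^{\psi_I/2}$. For a suitable choice of $r$, this is $\cosh r$ if $L<\infty$ and $e^r$ if $L=\infty$.

\textbf{Step 3. Completion.} In each chart $\B$ at a regular point, $f$ lifts to a holomorphic map. Since $Y\setminus P$ is connected, none of these maps is constant. So the complement of $Y^\circ=f^{-1}(D^\circ)$ is, away from $P$, locally the image of a proper analytic subset of $\B$. Paths can be lifted to $\B$ and pushed off this subset with an arbitrarily small change of length. Hence $Y^\circ$ is connected and has full measure, and $Y$ is the completion of its length metric.

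A rectifiable path in $Y^\circ$ projects to a compact subset of $D^\circ$, and so it lifts through $\Pi$. Thus $\Pi$ is a covering of $Y^\circ$.

Two points with the same image under $\Pi$ lie over the same point of $D$. In a nodal chart at that point they have the same limit of $\tau/\tau_j$, because $\log\tau$ is uniformly Lipschitz. If they are distinct, they must therefore be $(y,x)$ and $(\iota y,L-x)$, with $L<\infty$ and $\iota\Sigma=\Sigma$. Conversely, under these two conditions all such pairs are identified. Taking completions gives the spaces in case 1. The image $f(Y)$ is the image of $\Sigma$, whose cusps have been removed, so it contains no lc point.
\end{proof}

The proof also shows that, for every component $\Sigma$, both $L<\infty$ and $L=\infty$ are realized by suitable base points.

\subsection{Limits over a point}\label{overpoint}
In the rest of this section $f(Y)=\{x_\infty\}\subset\cS$, so that $\lambda'\to\infty$.

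\begin{lemma}\label{islc}
The point $x_\infty$ is an lc point.
\end{lemma}

\begin{proof}
Apply Lemma \ref{local} in any chart. On $E$, Proposition \ref{upper} gives $e^{-\varphi}\ge c\lambda^2\lambda'^{-C}$. Comparing with Equation \ref{onE}, we find $\epsilon_2\ge c/\lambda'$, and so $v_j\ge c\lambda^{-1}\lambda'^{-7}$. Hence
\[ \mu(\Phi_j(E))\ge c\,v_j\int_Ee^{-\varphi}\omega^2\ge c\lambda\lambda'^{-C}. \]
If $x_\infty$ were not an lc point, Proposition \ref{mass} would bound the left side by $C\lambda e^{-c\lambda'}$. This is impossible.
\end{proof}

By Proposition \ref{gradient}, the potentials $\phi_j-\phi_j(p_j)$ converge to a Lipschitz function $\phi$ on $Y$. The equation $\Delta\phi_j=2$ passes to the limit \cite{AH}:
\begin{equation}\label{weak}
\int_Y\langle\nabla\phi,\nabla\chi\rangle\,d\nu=-4\int_Y\chi\,d\nu
\end{equation}
for every compactly supported Lipschitz function $\chi$.

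In each chart, constant multiples of $\Phi_j^*s_0$ converge to a nowhere vanishing $G$-invariant section $\Omega^m$. The holomorphic $2$-form $\Omega$ is $\fn$-invariant, and
\[ |\Omega|^2=e^{-\phi},\qquad \omega=dd^c\phi . \]
By Proposition \ref{second}, $\fn$ contains commuting fields $\xi_1,\xi_2$ that are generically independent over $\C$. The holomorphic function $\Omega(\xi_1,\xi_2)$ is annihilated by both, so it is a nonzero constant. Thus the two fields are independent at every point.

The principal orbits have dimension $\dim\fn$. Indeed, an element of $\fn$ that vanishes at a point of a principal orbit acts trivially on the normal space. On the tangent space it acts by a map that is both skew and nilpotent, so the element is zero. Since $Y$ is not a point, $\dim\fn$ is $2$ or $3$. If it is $3$ in some chart, then $Y$ is one-dimensional by Section \ref{background}. Otherwise it is $2$ in every chart.

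\subsection{One-dimensional limits}

\begin{proposition}\label{dim1}
If $Y$ is one-dimensional, it is as in case 3 of Theorem \ref{mainthm}.
\end{proposition}

\begin{proof}
Here $Y$ is a line or a half-line, and $\nu=\varrho\,dr$. Consider a chart at an interior regular point, where the orbits are real hypersurfaces. By Equation \ref{isotropic}, $\fn$ is not abelian. So it is the Heisenberg algebra, with a basis $e_1,e_2,e_3$ such that $[e_1,e_2]=e_3$.

Let $\alpha$ be the contraction of $\omega$ with $\frac12\nabla\phi$. It is an invariant primitive of $\omega$. The function $z=\alpha(e_3)$ is an invariant Hamiltonian for $e_3$, and $\omega(e_1,e_2)=z$. Since $\omega$ has rank two on the orbits, $z\ne0$, and we may take $z>0$. With primes denoting derivatives in $r$,
\[ |e_3|=|z'|,\qquad \phi'z'=2z,\qquad \varrho\propto|e_1\wedge e_2\wedge e_3|=z|z'| . \]

The holomorphic functions $\Omega(e_3,e_1)$ and $\Omega(e_3,e_2)$ are invariant, hence constant. The imaginary part of $\overline{\Omega(e_3,e_1)}\,\Omega(e_3,e_2)$ is a fixed multiple of $e^{-\phi}|e_3|^2\omega(e_1,e_2)$. So $zz'^2=\kappa e^\phi$ for a constant $\kappa>0$. It follows that $(z^3)'=\frac32\kappa(e^\phi)'$, that is, $z^3=\frac32\kappa(e^\phi-b)$ for a constant $b$. Therefore
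\begin{equation}\label{ode}
\phi'^2=6(1-be^{-\phi}),\qquad \varrho\propto e^{\phi/2}(e^\phi-b)^{1/6}.
\end{equation}

We now cross the points of $P$. By Equation \ref{weak}, $\varrho\phi'$ is continuous and vanishes at an endpoint. In the interior $\varrho$ is continuous and positive. So $\phi'$ is continuous there, $b$ is the same on both sides of each point of $P$, and $e^\phi>b$. Thus Equation \ref{ode} holds throughout the interior, and we may assume $\phi'>0$.

If $Y=\R$, a solution with $\phi'>0$ exists for all $r$ only when $b=0$. Then $\phi'=\sqrt6=2a$ and $\varrho\propto e^{4ar/3}$. If $Y=[0,\infty)$, the condition $\varrho\phi'=0$ gives $b=e^{\phi(0)}$. Then $e^\phi=b\cosh^2(ar)$ and $\varrho\propto\sinh^{1/3}(ar)\cosh(ar)$.
\end{proof}

\subsection{Two-dimensional limits}

\begin{proposition}\label{dim2}
If $\dim\fn=2$ in every chart, then $Y$ is as in case 2 of Theorem \ref{mainthm}.
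\end{proposition}

\begin{proof}
\textbf{Step 1. The affine structure.} Choose holomorphic coordinates $w^a=x^a+i\vartheta^a$ in which $\fn$ is spanned by the fields $\partial/\partial\vartheta^a$. Then $\phi=\phi(x)$ and $\Omega$ is a constant multiple of $dw^1\wedge dw^2$. After scaling the coordinates we obtain Equation \ref{realMA}. Changes of such coordinates, and the elements of $G$, have the form $w\mapsto Mw+w_0$ with $M$ real and $\det M=\pm1$.

Suppose an element of $G$ fixes a point and its linear part $M$ is a nontrivial rotation. The fixed point is then nondegenerate, so nearby nontrivial elements of $\Gamma_j$ have fixed points too. This is impossible for deck transformations. So each stabilizer is trivial or is generated by a reflection, and $Y\setminus P$ is a smooth surface with totally geodesic boundary.

Over compact subsets of $Y\setminus P$, the manifolds $X_j$ carry nilpotent Killing structures converging to $\fn$ \cite{CFG}. Here these are local actions of a $2$-torus, so their holonomy preserves a lattice. Hence the linear holonomy of the affine structure along any orbifold loop is a limit of conjugates of matrices in $GL_2(\mathbb{Z})$. In particular it has integer trace.

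Let $A=\frac12\phi^{cd}\phi_{abd}$ be the difference between the Levi-Civita connection and the flat connection. Its trace is $\frac12d\phi$, by Equation \ref{realMA}. The usual formulas for a Hessian metric give, with $K$ the Gauss curvature,
\begin{equation}\label{hess}
2K=|A|^2-\tfrac14|d\phi|^2,\qquad \nabla^2\phi=2g-A\cdot d\phi .
\end{equation}
Since $\phi$ is Lipschitz, $K$ is bounded below. A locally Alexandrov space in which each point is joined to almost every point by a minimal geodesic has an Alexandrov completion \cite{NLi}. By Section \ref{background}, $Y$ is therefore an Alexandrov surface. In particular it is a topological surface with boundary, and its tangent cones are flat cones or sectors.

\textbf{Step 2. The points of $P$.} Let $q\in P$ and $r=d(q,\cdot)$. If $q$ is on the boundary we work on the double of $Y$ and make all choices equivariantly. The slices $\{\vartheta=\text{const}\}$ are totally geodesic, so $K$ is a sectional curvature of the chart. Thus $|\nabla^iK|\le C_ir^{-2-i}$. The rescalings at $q$ therefore converge smoothly, away from the vertex, to a flat cone of angle $2\pi\beta\le2\pi$. Hence $r^2K\to0$, and Equation \ref{hess} gives $r|A|\to0$.

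It follows that the flat holonomy around small circles converges to the rotation by $2\pi\beta$. So $2\cos2\pi\beta$ is an integer, and $\beta$ is either $1$ or one of the seven listed values.

Next take points $q_n$ at distance $r_n\to0$ from $q$, and put $M_n=\max(r_n,|d\phi|(q_n))$. By Equation \ref{hess}, the functions $(\phi-\phi(q_n))/(r_nM_n)$ converge in $C^2$ on the punctured cone to a function $\phi_0$ with
\[ \nabla^2\phi_0=2\kappa g,\qquad \kappa=\lim r_n/M_n\in[0,1]. \]
It is not constant, since either $\kappa=1$ or $|d\phi_0|=1$ at some point. So $\phi_0$ is $\kappa r^2$ plus an affine function, and the affine function is constant if $\beta<1$.

Choose a circle about the vertex on which $d\phi_0\ne0$. For large $n$, replace the corresponding disc in $Y$ by a smooth disc, and replace $\phi$ on it by the rescaled $\phi_0$, interpolating near the circle. The new function has at most one critical point in the disc, which is a nondegenerate minimum. It has exactly one if $\beta<1$.

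\textbf{Step 3. The topology.} Do this at each point of $P$. We obtain a smooth surface homeomorphic to $Y$, with a smooth function $\tilde\phi$ and a complete metric that agree with $\phi$ and $g$ outside a compact set. The gradient of $\tilde\phi$ is bounded and tangent to the boundary. By Equation \ref{hess}, all critical points of $\tilde\phi$ are nondegenerate minima.

Outside a compact set $K$ is bounded, hence so is $A$. So there is $\delta>0$ such that $\nabla^2\phi\ge g$ wherever $|d\phi|<\delta$ in that region. Along a downward gradient line starting at such a point far from the modified discs, $|d\phi|$ decays exponentially, and the line converges to a minimum. Consequently every downward gradient line on which $\tilde\phi$ is bounded below converges to a minimum.

Suppose there is a minimum. Its basin is open. The closure of the basin is invariant under the flow, and $\tilde\phi$ is bounded below on it. So each point of the closure lies in the basin of some minimum, which must be the same one because basins are open. Thus the basin is the whole surface. Then $Y$ is a plane or a half-plane and there is only one critical point. In particular, at most one point has $\beta<1$.

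If there is no minimum, then $\beta=1$ at every point and $|d\tilde\phi|$ is bounded below. The gradient flow identifies the surface with the product of $\R$ and a level set. The level set is a connected one-dimensional manifold, so it is $\R$, $[0,\infty)$, $S^1$ or $[0,1]$.
\end{proof}

\subsection{Proof of Theorems \ref{mainthm} and \ref{submainthm}}

\begin{proof}[Proof of Theorem \ref{mainthm}]
If $f(Y)$ meets $D^\circ$, then Proposition \ref{dim3} gives case 1 and shows that $x_\infty$ is not an lc point. Otherwise $x_\infty$ is an lc point by Lemma \ref{islc}. By Section \ref{overpoint}, either Proposition \ref{dim1} or Proposition \ref{dim2} then applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{submainthm}]
Take $m=m(V)$ as in Section \ref{stablelimit}. If no constant works, choose $(X_j,p_j)$ for which the statement fails with $C=j$, and pass to a subsequence as in Section \ref{families}. Some $s_i$, say $s_0$, does not vanish at $x_\infty$. By Proposition \ref{schwarz}, the coordinates $Z$ and their gradients are bounded on a ball of fixed radius about $p_j$. On this ball
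\[ \log|s_0|^2=-m\varphi-\log(1+|Z|^2)+\text{const} \]
has bounded gradient by Proposition \ref{gradient}. This contradicts the choice of the sequence.
\end{proof}

\end{document}
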